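\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\def\cB{{\mathcal{B}}}
\def\cC{{\mathcal{C}}}
\def\cM{{\mathcal{M}}}
\def\cO{{\mathcal{O}}}
\def\cS{{\mathcal{S}}}
\def\Mbar{{\overline{\mathcal{M}}}}
\def\bbC{\mathbb{C}}
\def\bbP{\mathbb{P}}
\def\bbQ{\mathbb{Q}}
\def\Vect{\mathrm{Vec}}
\def\Hom{\mathrm{Hom}}

\title{Reconstruction in Every Genus for Unitary Modular Tensor Categories, and Partition Functions without Vertex Operator Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a reconstruction theorem which applies to every unitary modular tensor category. For each compatible central charge $c>28$, the category has a modular invariant partition function in every genus, factorising at the boundary of moduli space as Friedan and Shenker require. In fact any solution in low genus extends to all genera. From these functions we build a vertex algebra, together with modules, intertwining operators and amplitudes of every genus, realising the given category faithfully. Its weight spaces are objects of a rigid symmetric category and need not be vector spaces, so the usual reconstruction conjecture is not settled here. As an application we disprove the geometrisation conjecture of Carpi and Codogni, and show that the space of stable Teichm\"uller modular forms of a fixed weight can be infinite-dimensional.
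\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

To recover a group from its representations one needs two things: a rigid symmetric category, and a functor from it to vector spaces. The second does not come for free. Deligne's categories Rep$(S_t)$, $t\in\bbC$, obey all the formal rules of representation theory, yet their objects can have non-integral dimension \cite{Del}. This paper finds the same division in conformal field theory.

The modules of a strongly rational vertex operator algebra (VOA), or of a completely rational conformal net, form a \textit{modular tensor category} (MTC). The \textit{reconstruction conjecture} asserts that each unitary MTC arises in this way. Progress has come one family at a time. Evans and Gannon \cite{EG} treated the twisted doubles of finite groups by permutation orbifolds; see \cite{DNR,Rie} for the VOA side. Categories close to pointed ones are studied in \cite{Bis,GR}. Very recently the Haagerup double and some of its relatives were realised \cite{Hua,DJX,ER}. Each of these constructions starts from a known VOA or net and uses special features of the category. None says anything about an arbitrary unitary MTC.

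An arbitrary MTC does give a vector bundle on each moduli space $\cM_g$ of curves. A realisation must single out a section of each bundle, its genus $g$ \textit{partition function}, and as a curve degenerates this section must tend to the partition functions of lower genus. Friedan and Shenker \cite{FS} proposed taking such a system of sections as the definition of the theory. In genus 1 the sections are vector-valued modular functions, which are well understood \cite{BG} and are the standard first test of a candidate category. Genus 2 was analysed in \cite{GKV} for the trivial category. Each further genus brings new constraints, and to our knowledge it has not been known whether they can all be met, except where a theory was already available.

We show that they can. Theorem 1 says that for every unitary MTC and every compatible central charge $c>28$ there is a solution in all genera, and that no solution in low genus is ever obstructed. (Throughout, we look for theories in which all states other than the vacuum have weight greater than 1.) The bound on $c$ is the same for all categories. Theorem 2 recovers from any solution the state spaces, the vertex operators and all amplitudes, and shows that they see the whole of the given MTC. Together these give our reconstruction theorem, Theorem 3.

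The state spaces we obtain are objects of a rigid symmetric category, manufactured from the partition function. This cannot be avoided, since their dimensions can be arbitrary complex numbers (Corollary 1). Carpi and Codogni \cite{CC} conjectured a precise form of the Friedan--Shenker proposal: for the trivial MTC, every factorising system comes from a holomorphic VOA. This is false for all $c\ge 48$ divisible by 8 (Corollary 2). It remains false if the character is required to have non-negative integer coefficients (section 3.3).

We should say plainly what is missing. We do not produce a functor to vector spaces, or a unitary structure, and we do not prove that our modules exhaust the simple ones. So Theorem 3 falls short of the reconstruction conjecture. What it shows is that the linear part of the problem, namely modular invariance and factorisation in all genera, can always be solved. An obstruction to the conjecture would have to use more, for instance integrality or positivity.

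The proof of Theorem 1 is an induction on the genus. The lower genera prescribe the partition function to first order along the boundary of $\Mbar_g$, and we extend it to the interior by solving a $\bar\partial$-equation. Unitarity of the MTC supplies the curvature needed for this. The canonical class $13\lambda-2\delta$ of $\Mbar_g$ dictates both the order to which the boundary data must be prescribed and the bound $c>26$ in genus $g\ge2$. Kodaira vanishing on $\Mbar_g$ was used earlier, to count states of three-dimensional gravity at a fixed genus, by Maloney \cite{Mal} and Eberhardt \cite{Ebe}. Theorem 2 carries out the suggestion of \cite{FS} that states be read off from expansions at the boundary, by means of the universal construction of \cite{BHMV}; see \cite{KOK} for its relation with Deligne's categories.

Section 2 recalls modular functors and plumbing, and defines our objects. The results are stated and illustrated in section 3, and proved in section 4.

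\section{Modular functors and partition functions}

\subsection{The bundles attached to a modular tensor category}

Fix a unitary MTC $\cC$. Write $\Phi$ for its set of simple objects, $0\in\Phi$ for the unit, and $d_i,\theta_i$ for the dimensions and twists. The $\theta_i$ are roots of unity. Call $c\in\bbQ$ \textit{admissible} if $e^{2\pi i c/8}$ is the phase of $\sum_id_i^2\theta_i$. The admissible numbers form one class modulo 8, and we fix one of them. A \textit{colour} is a pair $(i,h)\in\Phi\times\bbQ$ with $e^{2\pi ih}=\theta_i$, and $h$ is its \textit{weight}. The weights form a discrete set.

A \textit{curve} is a compact Riemann surface, possibly disconnected. Its Hodge line is $\lambda(X)=\det H^0(X,K_X)=\det R\Gamma(X,\cO)$. Only $\lambda^{\otimes4}$ will matter, so we ignore signs in isomorphisms of Hodge lines. A \textit{marked curve} has finitely many distinct points, each with a holomorphic local coordinate, a label in $\Phi$ and a polarity $\pm$. Reversing the polarity amounts to dualising the label. We write $\cM_g$ for the moduli stack, with $\cM_1$ meaning $\cM_{1,1}$, and $\delta$ for the boundary of $\Mbar_g$.

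The Reshetikhin--Turaev construction assigns a Hilbert space to the surface underlying a marked curve, and a vector to each 3-manifold bounding it which contains a labelled ribbon graph. These vectors span the space \cite{Tur}. Mapping classes act projectively and unitarily. The anomaly is the $(c/8)$th power of the signature class, which is the class of $\lambda^{\otimes4}$, and so it is cancelled by tensoring with $\lambda^{c/2}$. The result is the complex modular functor of $\cC$ at central charge $c$; see chapters 5 and 6 of \cite{BK}, and \cite{Seg}. We need two of its properties, (M1) here and (M2) next subsection.

\medskip\noindent\textbf{(M1)} Each marked curve $X$ has a finite-dimensional space $\cB(X)$. It is natural in $X$, multiplicative under disjoint union, and holomorphic in families. It sees the local coordinates only through their derivatives. Points labelled 0 may be erased, and $\cB(\bbP^1)=\bbC$. Over a simply connected base, a nowhere vanishing section $s$ of $\lambda$ identifies $\cB$, up to a constant unitary, with the trivial bundle whose fibre is the Reshetikhin--Turaev space. This gives a norm $\|\cdot\|_s$ and a notion of \textit{$s$-flat} section. Replacing $s$ by $us$ multiplies the flat sections by $u^{c/2}$.

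\subsection{Plumbing}

Take two marked points of $X$ of opposite polarity, whose coordinates $x,y$ are defined on disjoint discs $|x|\le r$, $|y|\le r'$. For $0<|q|<rr'$, the \textit{plumbed} curve $X_q$ is obtained by replacing the two discs with the annulus $xy=q$. For $q=0$ we get a nodal curve. Simultaneous plumbing at all nodes of a stable curve gives coordinates $(t,q_e)$ on its Kuranishi space, where $t$ parametrises the pointed normalisation and $\delta=\{\prod_eq_e=0\}$ \cite{ACG}.

The Hodge lines of $X$ and $X_q$ are compared as follows. Let $H$ be the space of $L^2$ functions on the two boundary circles. The boundary values of functions holomorphic outside the discs, on the discs, and on the annulus form subspaces $W_{\rm out}$, $W_+$ and $W_q$ respectively. The last is the closed span of
\begin{equation}\label{Wq}
(1,1),\qquad (x^n,q^ny^{-n}),\qquad (q^nx^{-n},y^n)\qquad(n\ge1).
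\end{equation}
The Fredholm maps $W_{\rm out}\oplus W_+\to H$ and $W_{\rm out}\oplus W_q\to H$ compute $R\Gamma(\cO)$ for $X$ and $X_q$. Let $\pi:H\to W_+$ delete the negative powers of $x$ and $y$. Then $1-\pi$ is trace class on $W_q$, and
\begin{equation}\label{P}
P:W_q\oplus\bbC\to W_+,\qquad P(w,a)=\pi(w)+a\,(1,0)
\end{equation}
is an isomorphism. It therefore identifies the two determinant lines, giving the \textit{sewing isomorphism} $\sigma_q:\lambda(X)\to\lambda(X_q)$; see section 6 of \cite{Seg}.

This is holomorphic in families, also at $q=0$. The isomorphisms for different pairs of points commute, and rescaling $x$ and $q$ together changes nothing. If $y$ is a M\"obius coordinate on a sphere not containing the other point, then plumbing just absorbs that sphere, and $\sigma_q$ is the identity. The \textit{standard cylinder} is $\bbP^1$ with coordinates $w$ at 0 and $1/w$ at $\infty$. Plumbing it to itself gives $\bbC^\times/q^{\mathbb{Z}}$, and
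\begin{equation}\label{eta}
\sigma_q(1)=\prod_{n\ge1}(1-q^n)^2\;dw/w\,.
\end{equation}

\medskip\noindent\textbf{(M2)} Write $X^i$ for $X$ with both points labelled $i$. A branch of $\log q$ determines an isomorphism $\iota_q:\bigoplus_i\cB(X^i)\to\cB(X_q)$. It sends $s$-flat sections to $\sigma_q(s)$-flat ones, and the summands to orthogonal subspaces. On the $i$th summand $q^h\iota_q$ is single-valued whenever $(i,h)$ is a colour. On the summand $i=0$, the limit at $q=0$ depends only on the nodal curve. These isomorphisms are natural, and commute for different pairs of points. They are the evident identifications when we plumb in a one-pointed sphere with M\"obius coordinate, or a standard cylinder (whose space $\cB$ has a distinguished basis vector). On vectors given by 3-manifolds, $\iota_q$ is, up to a nonzero scalar, gluing along discs about the two points.\medskip

Thus a holomorphic section $F$ of $\cB(X_q)$ over a punctured disc has a unique convergent expansion
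\begin{equation}\label{expand}
F=\sum_{(i,h)}q^h\,\iota_qF_{i,h}\,,\qquad F_{i,h}\in\cB(X^i),
\end{equation}
and likewise with several nodes. Estimates such as $o(q)$ will always refer to the norm $\|\cdot\|_{\sigma_q(s)}$, and be locally uniform in any other parameters.

\subsection{Partition functions and theories}

\noindent\textbf{Definition 1.} A \textit{partition function} of type $(\cC,c)$ is a sequence of holomorphic sections $Z_g$ of $\cB$ over $\cM_g$, $g\ge1$, with the following property. Put $Z(\bbP^1)=1$ and extend $Z$ multiplicatively to all curves. Then
\begin{equation}\label{fact}
Z(X_q)=\iota_qZ(X)+o(q)
\end{equation}
in every holomorphic plumbing family, where $Z(X)$ is placed in the summand $i=0$. A partition function \textit{through genus $g$} is a sequence $Z_1,\ldots,Z_g$ satisfying \eqref{fact} whenever the components of $X_q$ have genus at most $g$.\medskip

Modular invariance is the statement that $Z_g$ is defined over $\cM_g$. Condition \eqref{fact} says that the vacuum is the only state of weight at most 1 passing through a node.

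In genus 1, write $Z_1=\eta(\tau)^c\,\chi(\tau)\,(dw/w)^{c/2}$. Then $\chi=(\chi_i)_{i\in\Phi}$ is a holomorphic vector-valued modular function for the modular data of $(\cC,c)$, the \textit{character vector}. By \eqref{eta}, condition \eqref{fact} reads
\begin{equation}\label{genus1}
q^{c/24}\chi_0=1+O(q^2),\qquad q^{c/24}\chi_i=o(q)\quad(i\ne0).
\end{equation}

By a \textit{symmetric category} $\cS$ we mean a $\bbC$-linear, additive, idempotent complete, rigid symmetric monoidal category with End$(\mathbf 1)=\bbC$ and nondegenerate trace pairing. It need not be abelian, nor have finite-dimensional Hom-spaces. Statements about convergence or holomorphy of morphisms $f$ are understood to be about the numbers tr$(gf)$, for each fixed $g$.

\medskip\noindent\textbf{Definition 2.} A \textit{theory} of type $(\cC,c)$ with values in $\cS$ consists of the following. There is an object $V_{i,h}$ for each colour, with $V_{0,0}=\mathbf 1$ and all other $V_{i,h}$ with $h\le 1$ equal to 0. For each marked curve $X$, and each choice of weights making its labels into colours, there is a linear \textit{amplitude}
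$$A_X:\cB(X)^*\to\Hom_\cS\Bigl(\bigotimes_{-}V_{i,h}\,,\,\bigotimes_+V_{i,h}\Bigr),$$
the products being over the points of each polarity. We require:
\begin{itemize}
\item[(T1)] $A_X$ is natural, holomorphic and multiplicative in $X$, and points of colour $(0,0)$ may be erased;
\item[(T2)] $\bbP^1$ has amplitude 1, and the standard cylinder has amplitude the identity if its two weights agree and 0 otherwise;
\item[(T3)] $A_{X_q}(\xi)=\sum_{(i,h)}q^h\,\mathrm{tr}_{V_{i,h}}A_{X^i}(\iota_q^*\xi)$, the sum converging for $0<|q|<rr'$.
\end{itemize}
The theory is \textit{faithful} if the following holds. Let $X$ run over a versal family of connected curves with at least one marked point, with any holomorphic choice of local coordinates. Then for each nonzero flat section $\xi$ of $\cB^*$, we have $A_X(\xi)\ne0$ for some $X$ and some weights.\medskip

When $\cS=\Vect$ this is Segal's notion of a weakly conformal field theory \cite{Seg}, written one energy level at a time. Faithfulness says that the correlation functions span all of $\cB$, so that the fusion spaces, associators and braidings of $\cC$ can be read off from them. The amplitudes of unmarked curves form a partition function, with
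\begin{equation}\label{dims}
\chi_i=\sum_h\dim(V_{i,h})\,q^{h-c/24}\,.
\end{equation}

\section{Results and examples}

\subsection{Existence and reconstruction}

The problem left by \cite{FS} is to decide which pairs $(\cC,c)$ have a partition function. For large $c$ the answer is all of them.

\medskip\noindent\textbf{Theorem 1.} \textit{Let $\cC$ be a unitary MTC, and let $c$ be admissible.}

\smallskip\noindent\textbf{(a)} \textit{If $c>28$, there is a partition function of type $(\cC,c)$ through genus 1.}

\smallskip\noindent\textbf{(b)} \textit{If $c>26$ and $g\ge2$, every partition function through genus $g-1$ extends to one through genus $g$.}\medskip

In particular, when $c>26$ a character vector satisfying \eqref{genus1} can never be ruled out by modular invariance and factorisation in higher genus. Some bound on $c$ is needed in (a): for $\cC=\Vect$ and $c=8$ or 16, no modular function satisfies \eqref{genus1}.

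The next result has no restriction on $c$.

\medskip\noindent\textbf{Theorem 2.} \textit{Every partition function $Z$ of type $(\cC,c)$ comes from a faithful theory with values in a symmetric category $\cS_Z$. In this theory $V=\bigoplus_nV_{0,n}$ is a vertex algebra, each $V_i=\bigoplus_hV_{i,h}$ is a nonzero $V$-module, and the three-point amplitudes embed $\Hom_\cC(i\otimes j,k)$ into the space of intertwining operators from $V_i\otimes V_j$ to $V_k$.}\medskip

Here vertex algebras, modules and intertwining operators are graded objects of $\cS_Z$, and the usual axioms are imposed one weight at a time. Combining the two theorems gives:

\medskip\noindent\textbf{Theorem 3.} \textit{For every unitary MTC $\cC$ and every admissible $c>28$, there is a faithful theory of type $(\cC,c)$ with values in a symmetric category. In particular, every unitary MTC is realised in this sense at some central charge $c\le36$.}\medskip

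A symmetric tensor functor $\cS_Z\to\Vect$ would turn this into a theory with finite-dimensional weight spaces. It would still be faithful, since such a functor preserves traces. Whether $Z$ can be chosen so that the functor exists, for suitable $c$, is the question we leave open.

\subsection{Partition functions without vertex operator algebras}

Many choices of $Z$ admit no such functor, because it would make the dimensions in \eqref{dims} non-negative integers.

\medskip\noindent\textbf{Corollary 1.} \textit{Let $\cC$ be a unitary MTC and $c>76$ be admissible, or let $\cC=\Vect$ and $c\ge48$ be divisible by 8. Then for each $t\in\bbC$ there is a faithful theory of type $(\cC,c)$ with $\dim V_{0,2}=t$.}\medskip

For $\cC=\Vect$ we have $\cB=\lambda^k$ with $k=c/2$, and sections of $\lambda^k$ over $\Mbar_g$ are called Teichm\"uller modular forms of weight $k$. Consider sequences of them, $F_0=1,F_1,F_2,\ldots$, where $F_g$ restricts to $F_{g-1}$ on the non-separating boundary divisor and to $F_hF_{g-h}$ on the separating ones. In the language of \cite{CC} these are the \textit{group-like} stable forms. Each holomorphic VOA of central charge $2k$ gives one, with $F_1$ equal to $\eta^{2k}$ times its character. Conjecture 10.6 of \cite{CC} says that there are no others when $4|k$. Items 10.5(ii),(iii) there ask whether the space of stable forms of weight $k$ is finite-dimensional, and whether $\dim H^0(\Mbar_g,\lambda^k)$ stabilises as $g$ grows.

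\medskip\noindent\textbf{Corollary 2.} \textit{Let $k\ge24$ be divisible by 4. There are uncountably many group-like stable forms of weight $k$ which come from no holomorphic VOA. The space of stable forms of weight $k$ is infinite-dimensional, and $\dim H^0(\Mbar_g,\lambda^k)\ge g+1$ for all $g\geq1$.}

\subsection{Examples}

The Drinfeld double of any unitary fusion category has admissible central charges $8\mathbb{Z}$. So Theorem 3 realises all of them at $c=32$, including the double of the extended Haagerup category. The same holds for every twisted group double, whereas the central charge of the nets constructed in \cite{EG} depends on the group and the cocycle.

For $\cC=\Vect$ and $c=32$, the only solution of \eqref{genus1} is
$$\chi=j^{4/3}-992\,j^{1/3}=q^{-4/3}(1+139504\,q^2+\cdots).$$
At $c=48$ there is a line of solutions. Writing $J=j-744$, they are
$$\chi^t=J^2-393768+t=q^{-2}(1+t\,q^2+42987520\,q^3+\cdots),\qquad t\in\bbC.$$
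By Theorem 1(b) each $\chi^t$ extends to all genera. Now take an integer $t>42987520$. All coefficients of $\chi^t$ are then non-negative integers. But in a VOA the operator $L_{-1}$ is injective on the weight 2 space, so $\chi^t$ is not a character. Hence the conjecture of \cite{CC} cannot be repaired by imposing integrality and positivity on the genus 1 coefficients.

\section{Proofs}

\subsection{Plumbing to first order}

A given degenerating family can be presented by plumbing in many ways, and the curve $X$ depends on the presentation. The reason \eqref{fact} is a reasonable demand is that this dependence only begins at order $q^2$.

\medskip\noindent\textbf{Claim 1.} \textit{Let $U$ be a polydisc with coordinates $(t,q)$. Suppose a family of curves over $U$ is obtained by plumbing the same node in two ways: from $X$ with $xy=q$, and from $X'$ with $x'y'=q'$. Both $X$ and $X'$ may depend on $t$ and $q$. Let $G$ be a holomorphic section of $\cB$ on the moduli of unmarked curves, defined near $X|_{q=0}$. Then}
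$$\iota_qG(X)-\iota_{q'}G(X')=O(q^2).$$

\noindent\textit{Proof.} Near the node the total space is smooth, with coordinates $(t,x,y)$. After interchanging $x'$ and $y'$ if necessary, $x$ and $x'$ cut out the same divisor. So $x'=xu$ for a unit $u$, and similarly for $y'$ and $q'$.

Work over $R=\cO_U/(q^2)$. Write $u=u_0(x)+yu_1(x)+y^2u_2(x,y)$, suppressing $t$. On the punctured $x$-disc we have $y=q/x$, so $xy^2=0$ there and
$$x'=xu_0(x)+qu_1(x).$$
Thus $x'$ extends to a coordinate on the $x$-disc, with origin moved by $O(q)$. The same holds for $y'$. Hence over $R$ the families $X$ and $X'$ are the same family of unmarked curves, and they have the same space $W_+$.

Next compare the sewing isomorphisms. They are induced by the maps $P,P'$ of \eqref{P}, formed from two projections $\pi,\pi'$ onto $W_+$. Both projections preserve each of the two summands of $H$, and $\pi'-\pi=\pi'(1-\pi)$. Over $R$, the operator $1-\pi$ kills all the vectors \eqref{Wq} except $(x,q/y)$ and $(q/x,y)$, which it sends to $(0,q/y)$ and $(q/x,0)$. Therefore $P'P^{-1}=1+qN$, where
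$$N(x,0)=\pi'(0,1/y),\qquad N(0,y)=\pi'(1/x,0),$$
and $N$ kills the other monomials in $W_+$. The first of these vectors lies in the second summand and the second in the first, so tr$\,N=0$. Hence $\det(P'P^{-1})=1$, and the sewing isomorphisms agree over $R$.

Finally, choose a local generator $s$ of $\lambda$ on the moduli of unmarked curves, and an $s$-flat frame of $\cB$. The components of $G(X)$ and $G(X')$ in this frame differ by $O(q^2)$. By (M2), $\iota_q$ and $\iota_{q'}$ carry the frame to sections which agree at $q=0$, and which are flat for two generators of $\lambda$ with ratio $1+O(q^2)$. By (M1) these sections differ by a factor $1+O(q^2)$. \qquad\textit{QED to Claim 1}

\medskip\noindent\textbf{Claim 2.} \textit{Condition \eqref{fact} is automatic if one of the two points lies on a sphere which does not contain the other. To verify it in all remaining cases, it suffices to do so for one plumbing presentation of the Kuranishi family of each stable curve with one node.}

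\medskip\noindent\textit{Proof.} In the first case the fibres at $q=0$ have a rational tail. Contracting it gives a smooth family $X'$, and the original family is the blow-up of $X'$ along a section over $q=0$. If $x'$ is a coordinate on $X'$ vanishing on that section, then $y'=q/x'$ is a M\"obius coordinate on the tail. So the family is also obtained by plumbing $X'$ to a sphere with M\"obius coordinate. For this presentation \eqref{fact} holds exactly, by (M2). Now apply Claim 1.

In the remaining cases the relevant component of the nodal curve is stable, after marking a point if its genus is 1. The family is then pulled back from the Kuranishi family. Pulling back the given presentation and applying Claim 1 gives \eqref{fact}. \qquad\textit{QED to Claim 2}

\subsection{Local solutions}

Fix $g\ge1$, and suppose $Z$ is given through genus $g-1$; for $g=1$ this is just $Z(\bbP^1)=1$. Let $U$ be a Kuranishi chart of $\Mbar_g$. By a \textit{local solution} on $U$ we mean a holomorphic section $G$ of $\cB$ on $U\setminus\delta$ such that $G(X_q)=\iota_qZ(X)+o(q)$ near each point of $U$ whose curve has exactly one node. The right side involves only lower genera. By Claim 1 the condition does not depend on the presentation, so it is preserved by isomorphisms of charts. It is also preserved by taking averages.

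\medskip\noindent\textbf{Claim 3.} \textit{Each point of $\Mbar_g$ has a Kuranishi chart carrying a local solution.}

\medskip\noindent\textit{Proof.} At a smooth curve take $G=0$. Otherwise let $E$ be the set of nodes, and use plumbing coordinates $(t,q_e)_{e\in E}$. For $S\subseteq E$, let $X_S$ be the curve obtained from the normalisation by plumbing only the nodes outside $S$. If $S\ne\emptyset$, all components of $X_S$ have genus less than $g$, because a separating node of a stable curve has positive genus on both sides. Put
$$G_S=\Bigl(\prod_{e\in S}\iota_{q_e}\Bigr)Z(X_S),\qquad G=\sum_{\emptyset\ne S\subseteq E}(-1)^{|S|+1}G_S\,.$$
All nodes in $S$ carry the label 0, so $G_S$ is single-valued and holomorphic on $U\setminus\delta$.

Consider a point where $q_e=0$ and the other $q_f$ are nonzero. If $S$ is nonempty and $e\notin S$, then $X_S$ is obtained from $X_{S\cup\{e\}}$ by plumbing $e$. The hypothesis on lower genera, together with Claim 2, gives
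$$Z(X_S)-\iota_{q_e}Z(X_{S\cup\{e\}})=o(q_e).$$
Since the maps $\iota$ commute, $G_S-G_{S\cup\{e\}}=o(q_e)$. These two terms have opposite signs in $G$, and the only term left unpaired is $S=\{e\}$. So $G=G_{\{e\}}+o(q_e)$, which is the required condition. \qquad\textit{QED to Claim 3}

\subsection{Proof of Theorem 1}

By Claim 2, we must find a section of $\cB$ over $\cM_g$ which is a local solution on every chart. We use three known results.

\begin{itemize}
\item[(i)] Put $(m,p)=(13,2)$ if $g\ge2$, and $(m,p)=(2,1)$ if $g=1$. The bundle $K\otimes\lambda^{-m}$ on $\cM_g$ has a nowhere vanishing section $\mu$, with poles of order exactly $p$ along $\delta$. For $g\ge2$ this is the formula $K=13\lambda-2\delta$ on the stack $\Mbar_g$ \cite{HM}. For $g=1$ take $\mu=(dq/q)(dw/w)^{-2}$.
\item[(ii)] For $g\ge2$, the class $a\lambda-b\delta$ is ample if $a>11b>0$ \cite{CH}. For $g=1$ it is ample if $a>12b$, since $\delta=12\lambda$.
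\item[(iii)] Let $(Y^\circ,\omega)$ be a K\"ahler manifold of dimension $n$ which admits some complete K\"ahler metric; any quasi-projective manifold does. Let $\mathcal E$ be a Hermitian holomorphic vector bundle with curvature $\omega\otimes\mathrm{id}$. Then every square-integrable $\bar\partial$-closed $\mathcal E$-valued $(n,1)$-form is $\bar\partial$ of a square-integrable $\mathcal E$-valued $(n,0)$-form \cite{Dem}.
\end{itemize}

Choose a rational $\epsilon>0$ so small that no weight lies in $(1,1+2\epsilon]$, and that
$$L=a\lambda-b\delta,\qquad a=c/2-m,\quad b=2-p+\epsilon,$$
is ample. By (ii) this is possible if $c>26$ and $g\ge2$, or if $c>28$ and $g=1$.

Let $Y^\circ$ be the moduli space of curves with level 3 structure. It is a quasi-projective manifold, and a finite \'etale Galois cover of $\cM_g$. Let $Y$ be the normalisation in $Y^\circ$ of the coarse space of $\Mbar_g$. Some multiple $NL$ is very ample on $Y$. A basis $s_0,\ldots,s_\nu$ of its sections embeds $Y$ in $\bbP^\nu$, and on $Y^\circ$ we regard the $s_j$ as sections of $\lambda^{Na}$. For a local generator $s$ of $\lambda$ put
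$$\varphi_s=\frac1N\log\sum_j|s_j/s^{Na}|^2\,,\qquad |F\otimes s^{-m}|^2=\|F\|_s^2\,e^{-\varphi_s}.$$
By (M1) the second formula is independent of $s$. It defines a Hermitian metric on $\mathcal E=\cB\otimes\lambda^{-m}$ over $Y^\circ$. Since $\cB$ has $s$-flat orthonormal frames, the curvature is $\omega\otimes\mathrm{id}$, where $\omega=i\partial\bar\partial\varphi_s$ is a positive multiple of the Fubini--Study form. This is the step which needs $\cC$ to be unitary.

A section $F$ of $\cB$ gives an $\mathcal E$-valued form $F\mu$ of top holomorphic degree, whose square norm is a measure independent of $\omega$. In a plumbing chart, with $s$ generating $\lambda$ across $\delta$, we have $e^{-\varphi_s}\asymp\prod_e|q_e|^{-2b}$. Hence this measure is comparable to
\begin{equation}\label{measure}
\|F\|_s^2\,\prod_e|q_e|^{-4-2\epsilon}
\end{equation}
times Lebesgue measure.

\medskip\noindent\textbf{Claim 4.} \textit{Let $F$ be holomorphic on $U\setminus\delta$. Then \eqref{measure} is locally integrable on $U$ iff $F=o(q)$ at each smooth point of $\delta$.}

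\medskip\noindent\textit{Proof.} Expand $F$ as in \eqref{expand}, in all the $q_e$. If $F=o(q)$ at the smooth points of $\delta$, then only weights $h_e>1$ occur, and so all $h_e>1+2\epsilon$. Thus \eqref{measure} is locally $O(\prod_e|q_e|^{-2+2\epsilon})$, which is integrable. Conversely, near a smooth point of $\delta$ the terms of the expansion are orthogonal on each circle $|q|=\mathrm{const}$. A nonzero term of weight $h$ contributes $\int|q|^{2h-4-2\epsilon}\,d^2q$, which is finite only if $h>1+\epsilon$. \qquad\textit{QED to Claim 4}\medskip

Cover the coarse space of $\Mbar_g$ by the images $U_\alpha$ of finitely many Kuranishi charts with local solutions $G_\alpha$. After averaging over the automorphism group of each chart, we may regard $G_\alpha$ as a section on the part of $Y^\circ$ above $U_\alpha$. Choose smooth functions $\rho_\alpha$ on $\bbP^\nu$ which restrict to a partition of unity on $Y$, subordinate to the preimages of the $U_\alpha$. Put $G=\sum_\alpha\rho_\alpha G_\alpha$ and $f=\bar\partial(G\mu)$. Above $U_\beta$,
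$$G-G_\beta=\sum_\alpha\rho_\alpha(G_\alpha-G_\beta),\qquad f=\sum_\alpha\bar\partial\rho_\alpha\wedge(G_\alpha-G_\beta)\mu\,.$$
Each $(G_\alpha-G_\beta)\mu$ is locally square-integrable up to the boundary, by Claim 4. Each $|\bar\partial\rho_\alpha|_\omega$ is bounded, because $\rho_\alpha$ and $\omega$ are restricted from $\bbP^\nu$. As $Y$ is compact, $f$ is square-integrable on $Y^\circ$.

By (iii) we can write $f=\bar\partial(u\mu)$ with $u\mu$ square-integrable. Then $F=G-u$ is holomorphic, and every $(F-G_\beta)\mu$ is locally square-integrable up to the boundary. The Galois group fixes each $G_\beta$, and it preserves integrability of \eqref{measure}. So the average $Z_g$ of $F$ over this group has the same property, and it is a section over $\cM_g$. By Claim 4, $Z_g-G_\beta=o(q)$ at the smooth points of $\delta$. Thus $Z_g$ is a local solution on every chart. This proves both parts of Theorem 1.

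\subsection{The category $\cS_Z$}

Now let $Z$ be any partition function. A \textit{diagram} consists of a marked curve $X$ with a colour at each marked point, a covector $\xi\in\cB(X)^*$, and a set of disjoint \textit{edges}. An edge joins two points of the same colour and opposite polarity. Points on no edge are \textit{free}, and a diagram with no free points is \textit{closed}.

To evaluate a closed diagram, plumb all its edges and expand $Z$ of the resulting curve as in \eqref{expand}. Take the coefficient in $\cB(X)$ which belongs to the given colours, and apply $\xi$. The value is multiplicative under disjoint union, and holomorphic in $X$. Applying \eqref{fact} to one edge, with the other plumbing parameters fixed, shows:

\begin{itemize}
\item[(a)] An edge of colour $(0,0)$ may be deleted, with its endpoints, without changing the value. Any other edge of weight at most 1 makes the value 0.
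\end{itemize}

If a standard cylinder is inserted in an edge, with parameters $q_1,q_2$ at its ends, then the plumbed curve and the map $\iota$ depend only on $q_1q_2$. Hence:

\begin{itemize}
\item[(b)] Inserting a standard cylinder in an edge leaves the value unchanged. A standard cylinder with two different weights makes the value 0.
\end{itemize}

Define a category as follows. Its objects are finite lists of colours with polarities. A morphism from $\mathbf a$ to $\mathbf b$ is a formal linear combination of diagrams whose free points are listed by $\mathbf b$ and by $\mathbf a$ with polarities reversed. Composition joins free points by edges, and the tensor product is disjoint union. We factor out the \textit{negligible} morphisms, meaning those which have value 0 when closed up with any diagram from $\mathbf b$ to $\mathbf a$. These form a tensor ideal, since any way of closing up a larger diagram is in particular a way of closing up each of its parts.

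By (b), standard cylinders are identity morphisms in the quotient. With their ends permuted or moved to one side, they also give a symmetry and dualities. The trace of a morphism is the value of its closure, so the trace pairing is nondegenerate. A closed diagram equals its value times the empty diagram, so End$(\mathbf 1)=\bbC$. Let $\cS_Z$ be the additive idempotent completion. It is a symmetric category.

Let $V_{i,h}$ be the colour $(i,h)$ with positive polarity, and let $A_X(\xi)$ be the diagram $(X,\xi)$ with no edges. By (a), the one-pointed spheres give inverse isomorphisms between $V_{0,0}$ and $\mathbf 1$, points of colour $(0,0)$ may be erased, and the other $V_{i,h}$ with $h\le1$ vanish. This gives (T1), and (b) gives (T2).

For (T3), close up $(X_q,\xi)$ with any diagram. Its value is a coefficient, in the parameters of the new edges, of $Z$ on the completely plumbed curve. That coefficient is holomorphic for $0<|q|<rr'$, so it has a convergent expansion in $q$ there. Since the maps $\iota$ commute, the $(i,h)$ term of this expansion is the value of the diagram with one more edge, of colour $(i,h)$. This is (T3). Finally, an unmarked curve has amplitude $A_X(\xi)=\xi(Z(X))$. So we have a theory with partition function $Z$.

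\subsection{Proof of Theorem 2}

It remains to prove faithfulness and to produce the vertex algebra. Write $\tau(M,\Gamma)$ for the Reshetikhin--Turaev vector of a 3-manifold $M$ containing a labelled graph $\Gamma$. Trivialise $\lambda$ on Teichm\"uller space, so that $Z_g$ becomes a holomorphic function with values in the Reshetikhin--Turaev space of a closed surface $\Sigma$.

\medskip\noindent\textbf{Claim 5.} \textit{For each handlebody $B$ with boundary $\Sigma$, the vector $\tau(B)$ lies in the span of the values of $Z_g$.}

\medskip\noindent\textit{Proof.} Choose $g$ meridian discs cutting $B$ into a ball, and pinch their boundaries. The curves in this degeneration are obtained by plumbing $g$ pairs of points on $\bbP^1$. By \eqref{fact}, and up to a scalar factor, $Z_g$ tends to the image of $1\in\cB(\bbP^1)$ under the $g$ maps $\iota$. By (M2) this image is a nonzero multiple of $\tau(B)$. The span is finite-dimensional, hence closed. \qquad\textit{QED to Claim 5}\medskip

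Let $X$ and $\xi\ne0$ be as in the definition of faithfulness, and suppose that all amplitudes $A_X(\xi)$ vanish. Choose a connected 3-manifold $M$ bounded by $X$, containing a graph $\Gamma$ which ends at the marked points, with $\xi(\tau(M,\Gamma))\ne0$. Adding edges labelled 0 to $\Gamma$ does not change this number, so we may take $\Gamma$ connected. The complement of a regular neighbourhood of $\Gamma$ then has connected boundary. Any such 3-manifold becomes a handlebody after finitely many arcs are drilled out, and we can slide the ends of the arcs onto the neighbourhood of $\Gamma$. So after adding more edges labelled 0, we may assume that $\Gamma$ has a regular neighbourhood $M_0$ of genus at least 2 whose complement $B$ in $M$ is a handlebody.

The surface $\Sigma=\partial B$ is obtained by plumbing $X$ to $X'=\partial M_0$ at all their marked points. Put $\xi'=\tau(M_0,\Gamma)$, a covector for $X'$. By (M2), $\xi\otimes\xi'$ is a covector for $\Sigma$, which vanishes on the summands with other labels. Since $M=B\cup M_0$, its value on $\tau(B)$ is a nonzero multiple of $\xi(\tau(M,\Gamma))$. In particular this value is not 0.

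Now let $X$, the complex structure of $X'$, and the plumbing parameters all vary. The plumbed curves fill an open subset of Teichm\"uller space. On it, each coefficient in the expansion of $(\xi\otimes\xi')(Z_g)$ is the value of a closed diagram containing $(X,\xi)$, and so is 0. Hence $(\xi\otimes\xi')(Z_g)$ vanishes on all of Teichm\"uller space. By Claim 5, $\xi\otimes\xi'$ kills $\tau(B)$. This contradiction proves faithfulness. Applied to the standard cylinder, it shows that $V_i\ne0$.

Turn to the vertex algebra. Plumbing with coordinates $(ax,y)$ and parameter $q$ is the same as plumbing with $(x,y)$ and $q/a$. So multiplying a local coordinate by $a$ multiplies an amplitude by $a^{-h}$, where $h$ is the weight at that point.

Let $Y(z)$ be the amplitude of $\bbP^1$ with all labels 0, with coordinates $w-z$ and $w$ at two points of negative polarity, and $1/w$ at one of positive polarity. By the scaling rule, its component $V_{0,k}\otimes V_{0,l}\to V_{0,n}$ is a constant times $z^{n-k-l}$. Erasing a point of colour $(0,0)$ and using (T2) gives the vacuum and creation axioms.

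For the Borcherds identity, take the amplitude of $\bbP^1$ with coordinates $w-z_1$, $w-z_2$, $w$ and $1/w$, fix its four weights, and close it up with any diagram. This gives a homogeneous function $f(z_1,z_2)$, holomorphic off the lines $z_1=0$, $z_2=0$ and $z_1=z_2$. The four-pointed sphere is obtained by plumbing two three-pointed ones in each of the regions
$$|z_1|>|z_2|>0,\qquad |z_2|>|z_1|>0,\qquad |z_2|>|z_1-z_2|>0.$$
By (T3), the expansions of $f$ there are the corresponding closures of
$$Y(\cdot,z_1)Y(\cdot,z_2),\qquad Y(\cdot,z_2)Y(\cdot,z_1),\qquad Y(Y(\cdot,z_1-z_2)\,\cdot\,,z_2).$$
Since weights are non-negative, $f$ has a pole of finite order along each line, and so it is rational. The residue theorem now gives the Borcherds identity for the closures. At fixed weights that identity is a finite sum, and the trace pairing is nondegenerate, so it holds in $\cS_Z$. Thus $V$ is a vertex algebra.

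This argument only used that $\cB$ does not depend on the position $z_1$ of a point labelled 0. So it applies equally when the other three points are labelled $0,i,i$, or $i,j,k$. In the first case it makes $V_i$ a module. In the second it shows that each element of $\Hom_\cC(i\otimes j,k)$, regarded as a flat covector for the three-pointed sphere, gives an intertwining operator. (The derivative property follows from (T3): plumbing in the sphere with coordinates $w-z$ and $1/w$ translates a point by $z$.) A three-pointed sphere has no moduli, so by faithfulness a nonzero element gives a nonzero operator. This concludes the proof of Theorem 2.

Theorem 3 follows by induction on $g$ from Theorem 1, and then Theorem 2. Its last sentence holds because there is an admissible $c$ in $(28,36]$.

\subsection{Proof of Corollaries 1 and 2}

Theorem 1(a) gives a character vector $\chi$ of type $(\cC,c)$. If $c>76$, it also gives one, $\chi'$, of type $(\cC,c-48)$. For $\cC=\Vect$ and $c\ge48$, take instead $\chi'=j^{(c-48)/24}$. In both cases $\chi'$ has the same modular transformation law as $\chi$, and
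$$q^{c/24}\chi'_0=q^2+O(q^3),\qquad q^{c/24}\chi'_i=O(q^2)\quad(i\neq 0).$$
So $\chi+t\chi'$ satisfies \eqref{genus1} for all $t\in\bbC$. By Theorem 1(b) it extends to a partition function $Z^t$, and by Theorem 2 this comes from a faithful theory. According to \eqref{dims}, $\dim V_{0,2}$ is $t$ plus a constant. This proves Corollary 1.

Now take $\cC=\Vect$ and $c=2k$. By \eqref{fact}, $Z_g^t$ is bounded near the smooth points of $\delta$, so it extends to a section of $\lambda^k$ over $\Mbar_g$. Letting $q\to0$ in \eqref{fact} shows that the sequence $(Z^t_g)$ is group-like. It cannot come from a VOA unless $\dim V_{0,2}$ is an integer, which leaves uncountably many $t$.

Restrict $Z^t_g$ to the stable curves consisting of a chain of $g$ elliptic curves. The result is $(F+tF')^{\otimes g}$, where $F=\eta^c\chi$ and $F'=\eta^c\chi'$ are linearly independent modular forms. As $t$ varies, these tensors span the $g$th symmetric power of a 2-dimensional space, which has dimension $g+1$. Hence $\dim H^0(\Mbar_g,\lambda^k)\ge g+1$. The stable forms $Z^t$ themselves span a space of dimension at least $g+1$ for every $g$. This proves Corollary 2.

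\begin{thebibliography}{99}
\begin{scriptsize}
\addcontentsline{toc}{section}{References}

\bibitem{ACG} Arbarello, E., Cornalba, M., Griffiths, P. A.: {\sl Geometry of Algebraic Curves II.} Heidelberg: Springer, 2011.

\bibitem{BK} Bakalov, B., Kirillov, A. Jr.: {\sl Lectures on Tensor Categories and Modular Functors.} Providence: American Math. Soc., 2001.

\bibitem{BG} Bantay, P., Gannon, T.: {\sl Vector-valued modular functions for the modular group and the hypergeometric equation.} Commun. Number Theory Phys. 1 (2007), 651--680.

\bibitem{Bis} Bischoff, M.: {\sl Conformal net realizability of Tambara--Yamagami categories and generalized metaplectic modular categories.} arXiv:1803.04949.

\bibitem{BHMV} Blanchet, C., Habegger, N., Masbaum, G., Vogel, P.: {\sl Topological quantum field theories derived from the Kauffman bracket.} Topology 34 (1995), 883--927.

\bibitem{CC} Carpi, S., Codogni, G.: {\sl Vertex operator algebras, partition functions and Teichm\"uller modular forms.} arXiv:2605.26972.

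\bibitem{CH} Cornalba, M., Harris, J.: {\sl Divisor classes associated to families of stable varieties, with applications to the moduli space of curves.} Ann. Sci. \'Ec. Norm. Sup. 21 (1988), 455--475.

\bibitem{Del} Deligne, P.: {\sl La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel.} In: Algebraic Groups and Homogeneous Spaces. Mumbai: Tata Inst. Fund. Res., 2007, pp. 209--273.

\bibitem{Dem} Demailly, J.-P.: {\sl Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete.} Ann. Sci. \'Ec. Norm. Sup. 15 (1982), 457--511.

\bibitem{DJX} Dong, C., Jiao, X., Xu, F.: {\sl On the Haagerup vertex operator algebras.} arXiv:2611.04778.

\bibitem{DNR} Dong, C., Ng, S.-H., Ren, L.: {\sl Orbifolds and minimal modular extensions.} arXiv:2108.05225.

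\bibitem{Ebe} Eberhardt, L.: {\sl Off-shell partition functions in 3d gravity.} arXiv:2204.09789.

\bibitem{EG} Evans, D. E., Gannon, T.: {\sl Reconstruction and local extensions for twisted group doubles, and permutation orbifolds.} arXiv preprint, April 2018.

\bibitem{ER} Evans, D. E., Riesen, A.: {\sl Vertex operator algebra realizations of untwisted Haagerup--Izumi centers.} arXiv:2610.32928.

\bibitem{FS} Friedan, D., Shenker, S.: {\sl The analytic geometry of two-dimensional conformal field theory.} Nucl. Phys. B281 (1987), 509--545.

\bibitem{GKV} Gaberdiel, M. R., Keller, C. A., Volpato, R.: {\sl Genus two partition functions of chiral conformal field theories.} Commun. Number Theory Phys. 4 (2010), 295--363.

\bibitem{GR} Gannon, T., Riesen, A.: {\sl Orbifolds of pointed vertex operator algebras I.} arXiv:2410.00809.

\bibitem{HM} Harris, J., Mumford, D.: {\sl On the Kodaira dimension of the moduli space of curves.} Invent. Math. 67 (1982), 23--86.

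\bibitem{Hua} Huang, T.-C.: {\sl Haagerup conformal field theory at central charge eight.} arXiv:2610.14441.

\bibitem{KOK} Khovanov, M., Ostrik, V., Kononov, Y.: {\sl Two-dimensional topological theories, rational functions and their tensor envelopes.} Selecta Math. 28 (2022).

\bibitem{Mal} Maloney, A.: {\sl Geometric microstates for the three dimensional black hole?} arXiv:1508.04079.

\bibitem{Rie} Riesen, A.: {\sl Associated varieties of finite-group orbifolds.} arXiv:2611.03611.

\bibitem{Seg} Segal, G.: {\sl The definition of conformal field theory.} In: Topology, Geometry and Quantum Field Theory. Cambridge Univ. Press, 2004, pp. 421--577.

\bibitem{Tur} Turaev, V. G.: {\sl Quantum Invariants of Knots and 3-Manifolds.} Berlin: de Gruyter, 1994.

\end{scriptsize}
\end{thebibliography}
\end{document}
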